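\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\e}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Viscous instability of planar vortices]{Spectral bound and viscous instability for planar vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, as the viscosity $\nu$ tends to zero, the growth rate of the first angular mode of an arbitrary smooth vortex in $\R^2$. It equals $\frac12\sqrt{\nu|\Om''|}+o(\sqrt\nu)$, where $|\Om''|$ is maximized over the positive critical points of the angular velocity $\Om$. We deduce that viscosity can destabilize an inviscidly stable flow in the absence of any boundary. For an explicit unforced example, the nonlinear stability threshold is exponentially small, and we find its exponent.
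\end{abstract}

\maketitle

\section{Introduction}

This paper concerns a viscous incompressible fluid filling the plane:
\[
\pa_\tau u+u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad \operatorname{div}u=0.
\]
We put $\al=1/\nu$ and use the diffusive time $t=\nu\tau$. The vorticity $\omega=\pa_1u_2-\pa_2u_1$ then obeys
\begin{equation}\label{NS}
\pa_t\omega+\al\,u\cdot\nabla\omega=\Delta\omega,\qquad u=\nabla^\perp\Delta^{-1}\omega .
\end{equation}

A vortex is a velocity field $\Om\,x^\perp$ whose angular velocity $\Om$ depends only on $t$ and $r=|x|$. Its vorticity is $W=2\Om+r\Om'$, where $'=\pa_r$. We treat two settings. A \emph{free} vortex solves \eqref{NS}, which means that $\pa_tW=\Delta W$. A \emph{steady} vortex is independent of time and is maintained by a force, as in the Orr--Sommerfeld theory. In both settings the linearized equation is
\begin{equation}\label{LNS}
\pa_tw+\al\,\pa_\theta\Big(\Om w-\frac{W'}r\psi\Big)=\Delta w,\qquad \Delta\psi=w .
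\end{equation}
Its inviscid counterpart, for a fixed profile, is
\begin{equation}\label{LE}
\pa_\tau w+\pa_\theta\Big(\Om w-\frac{W'}r\psi\Big)=0 .
\end{equation}
Both equations preserve the angular modes $w_k(r)e^{ik\theta}$.

Near a wall, a small viscosity can destabilize a flow that is stable for the Euler equations. These are the Tollmien--Schlichting waves, constructed rigorously by Grenier, Guo and Nguyen \cite{GGN}. Without walls, the known results mostly point the other way. The Oseen vortex is stable at every Reynolds number \cite{GW}, and its stability improves as $\al$ grows \cite{LWZ,Ga}. Monotone shear flows without inviscid eigenvalues remain stable for small viscosity \cite{Jia}. Li and Zhao \cite{LZ} constructed a shear flow without boundaries which is stable initially and unstable later. There, diffusion carries the profile to one which is unstable for the Euler equations. This leaves the following question.
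\smallskip

{\bf Problem 1:} is there a smooth planar flow without boundary which is spectrally stable for the Euler equations at every instant, but exponentially unstable for the Navier--Stokes equations at all large Reynolds numbers?
\smallskip

The first angular mode is a natural place to look. Smith and Rosenbluth \cite{SR} solved \eqref{LE} for $k=1$. They found that this mode never grows exponentially, although it grows algebraically when $\Om$ has an interior extremum. Exponential growth was nevertheless observed in hollow electron columns \cite{Dr}, and small non-ideal corrections have been studied formally and numerically as possible causes \cite{Sm,FCB}. We know of no rigorous answer to the corresponding viscous question.
\smallskip

{\bf Problem 2:} find the growth rate of the first mode of a general vortex as $\al\to\infty$.
\smallskip

We solve both problems. The answer to the second is expressed by
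\begin{equation}\label{lambda}
\lambda(t)=\tfrac12\sup\big\{|\Om''(t,r)|^{1/2}:\ r>0,\ \Om'(t,r)=0\big\},
\end{equation}
with $\lambda=0$ if the set is empty.

\begin{itemize}
\item[1.] For every steady vortex, the spectral bound of the first mode is $\sqrt\al\,(\lambda+o(1))$. In the original time this is a growth rate $\lambda\sqrt\nu+o(\sqrt\nu)$ (Theorem \ref{thm:spec}).
\item[2.] For a free vortex, the first mode is amplified over $[0,T]$ by the factor $\exp\big(\sqrt\al\,(\int_0^T\lambda\,dt+o(1))\big)$, as long as the critical point realizing \eqref{lambda} keeps its lead (Theorem \ref{thm:growth}).
\item[3.] A suitable sum of two Oseen vortices of opposite signs is spectrally stable for the Euler equations, in all modes and at all times $t\in[0,T]$. Yet it has no algebraic stability threshold for \eqref{NS}. Its threshold is $\exp\big(-\sqrt\al\,(\int_0^T\lambda\,dt+o(1))\big)$ (Theorem \ref{thm:ex}).
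\end{itemize}

In the third result we follow the perturbation until it reaches a fixed power of the viscosity. We do not determine its size at saturation. Nor do we claim that viscosity accounts for the experiment \cite{Dr}.

The obstacle is the nonlocal term in \eqref{LNS}. To remove it we use the idea of Li, Wei and Zhang \cite{LWZ}. For the first mode of the Oseen vortex, they constructed a wave operator which turns the inviscid operator into multiplication by $\Om$ and has a local commutator with the diffusion. For a general profile their operator reads
\begin{equation}\label{T}
Tw_1=w_1-\frac{W'}{r^3\Om'}\int_0^rs^2w_1(s)\,ds .
\end{equation}
Li and Zhou \cite{LZh} adapted it to the Keller--Segel equation, again under a non-vanishing condition. In our problem, $T$ is singular exactly where the instability lives.

We therefore use the transpose $\cB$ of the inverse of $T$, which is bounded for every profile. Since $\cB$ is not boundedly invertible, we keep both $a$ and $\cB a$ as unknowns. This pair solves a $2\times2$ system which is local for a free vortex. Near a critical point of $\Om$, the system is a complex harmonic oscillator plus a constant matrix. The oscillator damps at the rate $\frac12\sqrt{\al|\Om''|}$, and the matrix amplifies at twice that rate.

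The reduced equation is a cylindrical analogue of the linearized Prandtl equation, with $\al$ in place of the tangential frequency. Our instability is the counterpart of the one found in that setting by Cowley, Hocking and Tutty \cite{CHT} and by G\'erard-Varet and Dormy \cite{GD}; see also \cite{DK}. A structure close to our system underlies the upper bounds of Dietert and G\'erard-Varet \cite{DG}. For the modes $|k|\ge2$ of the example we use Arnold's quadratic form, in the viscous manner of Gallay and \v Sver\'ak \cite{GS}.

\section{Reduction to a one-dimensional operator}

Time ranges over $I=[0,T]$ for a free vortex and over $I=[0,\infty)$ for a steady one. We assume that $\Om$ is smooth and even in $r$, and that
\begin{equation}\label{decay}
|\pa_t^i\pa_r^j\Om|\le C_{ij}(1+r)^{-2-j}\qquad\text{for all } i,j\ge0 .
\end{equation}
This holds when $W$ is a Schwartz function. Write $\Delta_n=\pa_r^2+\frac{n-1}r\pa_r$. A free vortex satisfies $\pa_t\Om=\Delta_4\Om$.

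Let $w=w_1(r)e^{i\theta}$ and $\psi=r\chi(r)e^{i\theta}$, and set $P=-\chi'/r$. Then
\begin{equation}\label{wP}
w_1=r\Delta_4\chi=-r^{-2}(r^4P)',\qquad \chi=\int_r^\infty sP\,ds,\qquad
\|\nabla\psi\|_{L^2(\R^2)}^2=2\pi\int_0^\infty|P|^2r^5dr .
\end{equation}
Thus the finite-energy fields of the first mode form the space $\cH=L^2(\R_+,r^5dr)$. We identify $\cH$ with the radial functions in $L^2(\R^6)$. We write $\|\cdot\|$ for its norm and $\langle f,g\rangle=\int_0^\infty fg\,r^5dr$ for the bilinear pairing.

Since $r^2W'=(r^3\Om')'$, we have
\[
r^2(\Om w_1-W'\chi)=-(r^4\Om P+r^3\Om'\chi)',\qquad
r^2(\Delta_2-r^{-2})w_1=-(r^4\Delta_6P)' .
\]
Multiplying \eqref{LNS} by $r^2$ and integrating from $0$, we obtain
\begin{equation}\label{P}
\pa_tP=\Delta_6P-i\al(\Om+\cB^*)P,\qquad \cB^*P=\frac{\Om'}r\int_r^\infty sP\,ds .
\end{equation}
The operator $\cB^*$ is the transpose of
\[
\cB a=\cI(r\Om'a),\qquad\text{where}\quad \cI f(r)=r^{-4}\int_0^rs^3f(s)\,ds=\int_0^1\sigma^3f(\sigma r)\,d\sigma .
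\]
By Minkowski's inequality, $\cI$ has norm at most $1$ on each $H^k(\R^6)$. Hence \eqref{P} is a bounded perturbation of the heat equation. We denote its propagator on $\cH$ by $S(t,s)$.

We shall estimate $S(t,s)$ through the transposed equation
\begin{equation}\label{a}
-\pa_ta=\Delta_6a-i\al(\Om+\cB)a ,
\end{equation}
which is solved backward in time. The pairing $\langle P(t),a(t)\rangle$ is constant.

Constants $C$ may depend on the vortex but not on $\al$, and $o(1)$ refers to the limit $\al\to\infty$.

\section{Growth of the first mode}

We say that the vortex satisfies (D) if there are $\gamma>0$ and continuous functions $0<r_1<\dots<r_n$ on $I$ such that, for every $t\in I$:
\begin{itemize}
\item each $r_j(t)$ is a critical point of $\Om(t,\cdot)$ at which $\frac12|\Om''|^{1/2}=\lambda(t)\ge\gamma$;
\item $\frac12|\Om''|^{1/2}\le\lambda(t)-\gamma$ at every other positive critical point.
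\end{itemize}
By \eqref{decay}, for each $\delta>0$ only finitely many critical points have $|\Om''|\ge\delta$. So every steady vortex with $\lambda>0$ satisfies (D). A free vortex satisfies (D) for small $T$ if $\lambda(0)>0$ is attained at only one point. Under (D), the implicit function theorem shows that $r_j$ and $\lambda$ are Lipschitz.

Set $h=\al^{-1/4}$ and $\ell=h^{3/4}$. Fix an even $\zeta\in C_c^\infty(-2,2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-1,1]$. Define
\begin{gather*}
\kappa_j(t)=\big(\tfrac i2\Om''(t,r_j(t))\big)^{1/2},\qquad \re\kappa_j(t)=\lambda(t),\\
g_{t,j}(r)=h^{-1/2}r^{-5/2}\,\zeta\Big(\frac{r-r_j}\ell\Big)\exp\Big(-\frac{\kappa_j(r-r_j)^2}{2h^2}\Big).
\end{gather*}
Then $\|g_{t,j}\|$ is bounded above and below, and $\|\pa_r^kg_{t,j}\|\le C_kh^{-k}$.

\begin{theorem}\label{thm:growth}
Assume \emph{(D)} and let $\e>0$. There is $C$ such that, for all large $\al$ and all $s\le t$ in $I$,
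\begin{equation}\label{up}
\|S(t,s)\|\le C\sqrt\al\,\exp\Big(\sqrt\al\int_s^t(\lambda+\e)\Big).
\end{equation}
If $t-s\ge C\al^{-1/2}$, then for some $j$,
\begin{equation}\label{low}
\|S(t,s)\overline{g_{s,j}}\|\ge C^{-1}\exp\Big(\sqrt\al\int_s^t(\lambda-\e)\Big).
\end{equation}
The bound \eqref{up} also holds for a steady vortex with $\lambda=0$.
\end{theorem}

For a steady vortex with $\lambda=0$ we use the convention $n=\gamma=0$.

\subsection{Reduction to the model system}

By \eqref{T} and \eqref{wP}, $Tw_1=-r\Om'(rP/\Om')'=r^2\Om'(\cB^*)^{-1}P$. So $\cB^*$ inverts the wave operator, up to a multiplication. The next lemma extends \cite[Lemmas 4.3 and 4.4]{LWZ}, in transposed form, to arbitrary profiles.

\begin{lemma}\label{lem:wave}
For smooth radial $a$,
\begin{align}
\cB(\Om+\cB)a&=\Om\,\cB a,\label{id1}\\
\cB\Delta_6a-\Delta_6\cB a&=-2\Om''a+\cI\big(r(\Delta_4\Om)'a\big).\label{id2}
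\end{align}
\end{lemma}

\begin{proof}
Let $b=\cB a$, so that $(r^4b)'=r^4\Om'a$. Then $r^4\Om'(\Om a+b)=(r^4\Om b)'$, and \eqref{id1} follows by integration.

For \eqref{id2}, put $Df=(r^{-3}(r^3f)')'$, $v=\Om'$ and $\eta=ra$. We have
\[
D(rf)=r\Delta_6f,\qquad Dv=(\Delta_4\Om)',\qquad r^3(vD\eta-\eta Dv)=\big(r^3(v\eta'-v'\eta)\big)' .
\]
Therefore
\[
r\cB\Delta_6a=r^{-3}\int_0^rs^3vD\eta\,ds=v\eta'-v'\eta+r^{-3}\int_0^rs^3\eta\,Dv\,ds .
\]
We also have $r\Delta_6b=D(rb)=(v\eta)'$. Subtracting gives \eqref{id2}.
\end{proof}

For a fixed profile, \eqref{id1} gives
\begin{equation}\label{euler}
e^{-i\tau(\Om+\cB)}=e^{-i\tau\Om}(1-i\tau\cB),
\end{equation}
as one checks by differentiating in $\tau$. This is a form of the solution found in \cite{SR}. It shows that the velocity of the inviscid first mode grows at most linearly.

Now let $a$ solve \eqref{a}, and set $U=(U_1,U_2)=(a,\sqrt\al\,\cB a)$. By Lemma \ref{lem:wave},
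\begin{equation}\label{sys}
-h^2\pa_tU=\big(h^2\Delta_6-ih^{-2}\Om+N_{\Om''}\big)U+(0,\cR U_1),\qquad
N_\beta=\begin{pmatrix}0&-i\\-2\beta&0\end{pmatrix}.
\end{equation}
For a free vortex, the term $(\pa_t\cB)a$ cancels the last term of \eqref{id2}, and $\cR=0$. For a steady vortex, $\cR a=\cI(rF'a)$ with $F=\Delta_4\Om$.

The estimates of the next three subsections apply to all solutions of \eqref{sys}, whether or not $U_2=\sqrt\al\,\cB U_1$.

\subsection{The oscillator}

\begin{lemma}\label{lem:osc}
Let $0<|\beta|\le\sup|\Om''|$. Let $\kappa=(i\beta/2)^{1/2}$, with $\lambda_\beta:=\re\kappa=\frac12|\beta|^{1/2}$, and let
\[
\mathcal A_d=\Delta_y-\kappa^2|y|^2+N_\beta\qquad\text{on } L^2(\R^d)^2 .
\]
For $d=1,6$ and $\sigma\ge0$,
\[
\|e^{\sigma\mathcal A_d}\|\le C(1+\sigma)e^{(2-d)\lambda_\beta\sigma}.
\]
If $\lambda_\beta\ge\gamma>0$, then $\|e^{\sigma\mathcal A_1}-e^{\kappa\sigma}\Pi\|\le C_\gamma$, where
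\[
\Pi V=\frac12\Big(\frac\kappa\pi\Big)^{1/2}\Big(\int_\R e^{-\kappa z^2/2}\Big(V_1+\frac{V_2}{2i\kappa}\Big)dz\Big)\,e^{-\kappa y^2/2}\,(1,2i\kappa).
\]
\end{lemma}

\begin{proof}
The scalar semigroup $e^{\sigma(\pa_y^2-\kappa^2y^2)}$ is a contraction. With $q=e^{-2\kappa\sigma}$, Mehler's formula gives its kernel as
\[
e^{-\kappa\sigma}\Big(\frac{\kappa}{\pi(1-q^2)}\Big)^{1/2}\exp\Big(-\kappa\,\frac{(1+q^2)(y^2+z^2)-4qyz}{2(1-q^2)}\Big).
\]
For small $|q|$, the factor following $e^{-\kappa\sigma}$ differs from its value at $q=0$ by $O(|q|)$ in $L^2(dy\,dz)$. Hence the semigroup equals $e^{-\kappa\sigma}\Pi_0+O(e^{-3\lambda_\beta\sigma})$ for all $\sigma\ge0$, where $\Pi_0$ has the kernel $(\kappa/\pi)^{1/2}e^{-\kappa(y^2+z^2)/2}$. By scaling, the constant does not depend on $\beta$. In dimension $d$ the semigroup is a tensor product, so its norm is at most $Ce^{-d\lambda_\beta\sigma}$.

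The matrix $N_\beta$ commutes with this semigroup and satisfies $N_\beta^2=4\kappa^2$. Thus
\[
e^{\sigma N_\beta}=\cosh(2\kappa\sigma)+\frac{\sinh(2\kappa\sigma)}{2\kappa}N_\beta .
\]
Its norm is at most $C(1+\sigma)e^{2\lambda_\beta\sigma}$. If $\lambda_\beta\ge\gamma$, it equals $\frac12e^{2\kappa\sigma}(1+N_\beta/2\kappa)+O(e^{-2\lambda_\beta\sigma})$. Multiplying the two factors proves the lemma.
\end{proof}

\subsection{Resolvent estimate away from the critical points}

Fix $t_0\in I$, and put
\[
A=h^2\Delta_6-ih^{-2}\Om(t_0,\cdot),\qquad \cM=\{r:|\Om'(t_0,r)|\ge h^{7/8}\}.
\]
The next proof uses a sign multiplier, as in \cite[Section 4.3]{LWZ}.

\begin{lemma}\label{lem:res}
For small $h$, all $\xi\in\R$ and all radial $f\in H^2(\R^6)$,
\[
\|1_{\cM}f\|^2\le Ch^{1/24}\big(\|f\|^2+\|(i\xi-A)f\|^2\big).
\]
\end{lemma}

\begin{proof}
Write $G=(i\xi-A)f=-h^2\Delta_6f+iqf$, where $q=h^{-2}\Om(t_0,\cdot)+\xi$. Normalize $\|f\|^2+\|G\|^2=1$. Testing with $\bar f$ gives $\|hf'\|\le1$.

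Let $Z$ be the zero set of $q$, and let $\e_h=h^{1/24}$. The function
\[
\varphi=\operatorname{sgn}(q)\min\Big(1,\frac{\operatorname{dist}(r,Z)}{\e_hh}\Big)
\]
satisfies $|h\varphi'|\le\e_h^{-1}$. Testing with $\varphi\bar f$ and taking the imaginary part, we get
\begin{equation}\label{q}
\int_0^\infty|q\varphi|\,|f|^2r^5dr\le2\e_h^{-1}.
\end{equation}
If $r\in\cM$, then $r\ge h^{7/8}/C$ and $|\Om'|\ge\frac12h^{7/8}$ on $[r-3h,r+3h]$. We split $\cM$ into two parts.
\smallskip

{\bf Case 1.} $\operatorname{dist}(r,Z)\ge\e_hh$. The function $q$ is monotone and has no zero on $(r-\e_hh,r+\e_hh)$. Hence $|q(r)|\ge\frac12\e_hh^{-1/8}$. By \eqref{q}, these points contribute at most $C\e_h^{-2}h^{1/8}=C\e_h$.
\smallskip

{\bf Case 2.} $|r-z|<\e_hh$ for some $z\in Z$. The intervals $(z-h,z+h)$ around the zeros that occur here are disjoint, and the weight $r^5$ varies by a bounded factor on each of them. The one-dimensional Sobolev inequality gives
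\[
\int_{|r-z|<\e_hh}|f|^2r^5dr\le C\e_h\int_{|r-z|<h}\big(|f|^2+|hf'|^2\big)r^5dr .
\]
The sum over these zeros is at most $C\e_h$.
\end{proof}

\subsection{Evolution on the time scale $\al^{-1/2}$}

Define
\[
\phi_{t,j}=(1,2i\kappa_j)\,g_{t,j},\qquad
c_{t,j}(U)=\frac12\Big(\frac{\kappa_j}\pi\Big)^{1/2}\Big\langle g_{t,j},\,U_1+\frac{U_2}{2i\kappa_j}\Big\rangle .
\]
If $|t-t'|=O(h^2)$, the points $r_j$ move by $O(h^2)=o(h)$. Consequently
\begin{equation}\label{dual}
\|g_{t,j}-g_{t',j}\|=o(1),\qquad c_{t',i}(\phi_{t,j})=\delta_{ij}+o(1).
\end{equation}

\begin{lemma}\label{lem:win}
There is $C_0$ with the following property. Given $L_0\ge1$, let $h$ be small enough, let $1\le L\le L_0$, and let $[t_0-Lh^2,t_0]\subset I$. Then every solution of \eqref{sys} satisfies
\[
\Big\|U(t_0-Lh^2)-\sum_{j=1}^ne^{L\kappa_j(t_0)+i\vartheta_j}\,c_{t_0,j}(U(t_0))\,\phi_{t_0,j}\Big\|
\le C_0L\,e^{L(\lambda(t_0)-\gamma)}\|U(t_0)\|,
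\]
where $\vartheta_j=-h^{-4}\int_{t_0-Lh^2}^{t_0}\Om(t,r_j(t_0))\,dt$.
\end{lemma}

\begin{proof}
We use the time $\sigma=(t_0-t)/h^2\in[0,L]$ and regard $U$ as a function of $\sigma$. By density, we may assume that $U(0)\in H^2$ and $\|U(0)\|=1$. In this proof $o(1)$ is uniform in $t_0$, $L$ and $U(0)$. The energy estimate gives
\begin{equation}\label{en}
\sup_\sigma\|U\|^2+\int_0^L\|hU'\|^2d\sigma\le C_{L_0}.
\end{equation}

{\bf Step 1.} \emph{The set $\cM$ and the term $\cR$ are negligible.}
Since $\Om(t)-\Om(t_0)=O(L_0h^2)$, we have $\|(\pa_\sigma-A)U\|\le C_{L_0}$. Let $\varsigma\in C_c^\infty(0,L)$. Apply Lemma \ref{lem:res} to the Fourier transform of $\varsigma U$ in $\sigma$. Plancherel's theorem gives $\int\varsigma^2\|1_\cM U\|^2d\sigma=o(1)$. We can take $0\le\varsigma\le1$ with $\varsigma=1$ outside an arbitrarily short set. With \eqref{en}, this yields
\begin{equation}\label{M}
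\int_0^L\|1_\cM U\|^2d\sigma=o(1).
\end{equation}

For a steady vortex, the squared Hilbert--Schmidt norm of $\cR1_{\cM^c}$ equals $\frac12\int_{\cM^c}r|F'|^2dr$. As $h\to0$, the sets $\cM^c$ decrease to $\{\Om'=0\}$. The derivatives $\Om''$ and $\Om'''$, and hence $F'$, vanish almost everywhere on that set. So the norm tends to zero by dominated convergence. Together with \eqref{M}, this gives
\begin{equation}\label{R}
\int_0^L\|\cR U_1\|\,d\sigma=o(1).
\end{equation}

{\bf Step 2.} \emph{A partition of unity.}
Let $\delta>0$ be a small number depending on $L_0$, with $\delta\le\gamma^2$ if $n\ge1$. In this step $\Om$ is evaluated at $t_0$. Put
\[
\mathcal C=\{\rho\ge0:\ \Om'(\rho)=0,\ |\Om''(\rho)|\ge\delta/2\}.
\]
Since $\Om'''$ is bounded, each point of $\mathcal C$ is at distance at least $\delta/C$ from every other critical point. Recall that the origin is always a critical point. By \eqref{decay}, $\mathcal C$ has at most $C_\delta$ elements.

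If $|\Om''(r)|\ge\delta$, then $|\Om''|\ge\delta/2$ within distance $\delta/C$ of $r$. According to whether or not $\Om'$ vanishes in that interval, we find in both cases
\begin{equation}\label{slope}
|\Om'(r)|\ge C_\delta^{-1}\min\big(1,\operatorname{dist}(r,\mathcal C)\big).
\end{equation}

Define
\[
\zeta_\rho=\zeta\Big(\frac{r-\rho}\ell\Big)\ \ (\rho\in\mathcal C),\qquad
\zeta_\flat=\Big(1-\sum_\rho\zeta_\rho\Big)\zeta\Big(\frac{\Om''}\delta\Big),\qquad
\zeta_\sharp=1-\zeta_\flat-\sum_\rho\zeta_\rho .
\]
For small $h$ the $\zeta_\rho$ have disjoint supports, and \eqref{slope} shows that $\zeta_\sharp$ is supported in $\cM$. For each cutoff $\zeta_*$ in this list,
\[
\|[h^2\Delta_6,\zeta_*]U\|\le C_\delta\,h\ell^{-1}\big(\|hU'\|+\|U\|\big).
\]
By \eqref{en} and \eqref{R}, the function $V=\zeta_*U$ therefore solves
\begin{equation}\label{loc}
\pa_\sigma V=\big(h^2\Delta_6-ih^{-2}\Om(t)+N_{\Om''(t)}\big)V+o(1)\qquad\text{in } L^1(0,L;\cH^2).
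\end{equation}

{\bf Step 3.} \emph{The pieces $\zeta_\sharp U$ and $\zeta_\flat U$.}
The energy estimate for \eqref{loc} gives $\|\zeta_\sharp U(L)\|\le C_{L_0}\|\zeta_\sharp U(\sigma)\|+o(1)$ for every $\sigma$. Averaging in $\sigma$ and using \eqref{M}, we obtain $\|\zeta_\sharp U(L)\|=o(1)$.

On the support of $\zeta_\flat$ we have $|\Om''(t)|\le2\delta+o(1)$. The nilpotent matrix $N_0$ commutes with the scalar part of \eqref{loc}, whose propagator is a contraction. Hence
\[
\|\zeta_\flat U(L)\|\le(1+L)\big(1+C_{L_0}\delta+o(1)\big)\le3L,
\]
once $\delta$ is fixed small enough.

{\bf Step 4.} \emph{The pieces $\zeta_\rho U$.}
Let $\rho>0$, $\beta=\Om''(t_0,\rho)$ and $y=(r-\rho)/h$. The map $V\mapsto h^{1/2}r^{5/2}V$ is an isometry into $L^2(\R,dy)^2$. It transforms $h^2\Delta_6$ into $\pa_y^2-15h^2/(4r^2)$. On the support of $\zeta_\rho$,
\[
h^{-2}\big(\Om(t,r)-\Om(t,\rho)\big)=\tfrac12\beta y^2+O(h^{-2}\ell^3+L_0\ell),\qquad \Om''(t,r)=\beta+o(1),
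\]
and $h^{-2}\ell^3=h^{1/4}$. Duhamel's formula applied to \eqref{loc} gives, in the variable $y$,
\[
\zeta_\rho U(L)=\exp\Big(-ih^{-2}\int_0^L\Om(t,\rho)\,d\sigma\Big)\,e^{L\mathcal A_1}\,\zeta_\rho U(0)+o(1).
\]
If $0\in\mathcal C$, the same formula holds for $\rho=0$, with $y=x/h\in\R^6$ and $\mathcal A_6$ in place of $\mathcal A_1$.

We now apply Lemma \ref{lem:osc}. For $\rho=r_j(t_0)$ it produces the $j$th term of the sum in the statement, with an error $O(1)$. For every other $\rho\in\mathcal C$, including $\rho=0$, it gives
\[
\|\zeta_\rho U(L)\|\le CLe^{L(\lambda(t_0)-\gamma)}\|\zeta_\rho U(0)\|+o(1).
\]
These pieces have disjoint supports. Their sum therefore has norm at most $CLe^{L(\lambda(t_0)-\gamma)}+o(1)$, with $C$ independent of $\delta$. Adding all the pieces proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:growth}}

By Lemma \ref{lem:win}, a time step of length $Lh^2$ multiplies $\|U\|$ by at most $CLe^{L\lambda(t_0)}$. Choose $L$ so that $L^{-1}\log(CL)\le\e/2$. Cover $[s,t]$ by such steps and one shorter step, on which we use \eqref{en}. The function $\lambda$ is Lipschitz, and $\|a\|\le\|U\|\le C\sqrt\al\,\|a\|$ when $U=(a,\sqrt\al\,\cB a)$. This gives the bound \eqref{up} for the propagator of \eqref{a}, and hence for its transpose $S(t,s)$.

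For \eqref{low} we use an invariant cone. Write $c_t=(c_{t,j})_{j\le n}$. Fix $C_1\ge1$ such that
\[
|c_t(U)|\le C_1\|U\|,\qquad \Big\|\sum_j z_j\phi_{t,j}\Big\|\le C_1|z|\quad (z\in\mathbb C^n).
\]
Take $L$ large, so that $e_L:=C_0Le^{-\gamma L/2}$ is small. If $t-s\ge Lh^2$, we can divide $[s,t]$ into equal steps of length $L'h^2$ with $L'\in[L/2,L]$.

Consider one step, from $t_0$ down to $t_1$. Put $z=c_{t_0}(U(t_0))$ and suppose that
\begin{equation}\label{cone}
\|U(t_0)\|\le4C_1|z| .
\end{equation}
Lemma \ref{lem:win} gives
\begin{equation}\label{step}
U(t_1)=e^{L'\lambda(t_0)}\Big(\sum_j\tilde z_j\phi_{t_0,j}+E\Big),\qquad |\tilde z_j|=|z_j|,\qquad \|E\|\le4C_1e_L|z| .
\end{equation}
If $e_L$ and $h$ are small, we deduce from \eqref{dual} that
\[
|c_{t_1}(U(t_1))|\ge\tfrac12e^{L'\lambda(t_0)}|z|,\qquad \|U(t_1)\|\le2C_1e^{L'\lambda(t_0)}|z| .
\]
Thus \eqref{cone} holds again at $t_1$.

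We must start in the cone with a solution that comes from \eqref{a}. Take $a(t)=g_{t,1}$, and let $y=(r-r_1)/h$. Since $\Om''(r_1)=-2i\kappa_1^2$, Taylor's formula gives, uniformly in $r$,
\begin{align*}
h^{-2}\int_0^rs^4\Om'g_{t,1}\,ds
&=h^{-1/2}r_1^{3/2}\Big(\Om''(r_1)\int_{-\infty}^yy'e^{-\kappa_1y'^2/2}dy'+O(h)\Big)\\
&=h^{-1/2}r_1^{3/2}\big(2i\kappa_1e^{-\kappa_1y^2/2}+O(h)\big).
\end{align*}
The left side vanishes for $r<r_1/2$, and $r^{-4}1_{r>r_1/2}$ belongs to $\cH$. Therefore $\|U(t)-\phi_{t,1}\|=O(h^{1/2})$. So \eqref{cone} holds at time $t$, with $|z|=1+o(1)$.

We iterate down to the time $s$. There are at most $2\sqrt\al\,(t-s)/L$ steps, and each loses a factor at most $2$. In the last step, choose $j$ with $|z_j|$ maximal, and pair the first component of \eqref{step} with $\overline{g_{s,j}}$. For $L$ large, depending on $\e$, we obtain
\[
|\langle\overline{g_{s,j}},a(s)\rangle|\ge C^{-1}\exp\Big(\sqrt\al\int_s^t(\lambda-\e)\Big).
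\]
The left side equals $|\langle S(t,s)\overline{g_{s,j}},g_{t,1}\rangle|$. This proves \eqref{low}. \qed

\section{Spectral bound}

For a steady vortex, set
\[
\mathcal L_\al=\Delta_6-i\al(\Om+\cB^*),\qquad \Sigma(\al)=\sup\{\re z:\ z\in\sigma(\mathcal L_\al)\}.
\]
Thus $\mathcal L_\al$ is the linearized Navier--Stokes operator on the finite-energy fields of the first mode.

\begin{theorem}\label{thm:spec}
Every steady vortex satisfying \eqref{decay} obeys
\[
\lim_{\al\to\infty}\al^{-1/2}\,\Sigma(\al)=\lambda .
\]
If $\lambda>0$ and $\al$ is large, then $\mathcal L_\al$ has an eigenvalue $z$ with $\re z=\Sigma(\al)$. Every such eigenvalue satisfies
\[
z=-i\al\,\Om(r_j)+\tfrac12\big(1+i\operatorname{sgn}\Om''(r_j)\big)\sqrt{\al|\Om''(r_j)|}+o(\sqrt\al)
\]
for one of the points $r_j$ which realize \eqref{lambda}.
\end{theorem}

\begin{proof}
The operators $\Om$ and $\cB=\cI\,r\Om'$ are bounded. They are also relatively compact with respect to $\Delta_6$, because $\Om$ and $r\Om'$ vanish at infinity. Hence $\mathcal L_\al$ and its transpose generate analytic semigroups and have essential spectrum $(-\infty,0]$. Each half-plane $\re z\ge c>0$ contains only finitely many spectral points, and these are eigenvalues of both operators.

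In particular, $\Sigma(\al)\ge0$ and $\Sigma(\al)=\lim_{t\to\infty}t^{-1}\log\|S(t,0)\|$. Theorem \ref{thm:growth} now gives the limit, and the existence of $z$ when $\lambda>0$.

Let $a$ be an eigenfunction of the transpose for $z$. Normalize $U=(a,\sqrt\al\,\cB a)$ by $\|U\|=1$. A backward step of length $L'h^2$ multiplies $U$ by $e^{L'h^2z}$, and $h^2\re z\to\lambda$. Apply Lemma \ref{lem:win} with $L'\in[L/2,L]$ and $L$ large. Comparing norms shows that $|c_j(U)|\ge C^{-1}$ for some $j$.

Apply $c_j$ to the same estimate, and put $\xi=h^2z+ih^{-2}\Om(r_j)-\kappa_j$. For small $h$ we get
\[
|e^{L'\xi}-1|\le Ce_L\qquad\text{for all } L'\in[L/2,L].
\]
Taking quotients, we obtain the same bound for $L'\in[0,L/2]$, with a larger $C$. Hence $|\xi|\le Ce_L/L$. Since $L$ is arbitrarily large, $\xi=o(1)$.
\end{proof}

\section{A vortex destabilized by viscosity}

Consider the free vortex
\begin{equation}\label{W}
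W(t,r)=\frac1{t+s_0}\,e^{-\frac{r^2}{4(t+s_0)}}-\frac2{t+1}\,e^{-\frac{r^2}{4(t+1)}},\qquad 0\le t\le T .
\end{equation}
Here $s_0,T>0$ and $s_0+T\le\mu_0$, where $\mu_0$ is the absolute constant of Lemma \ref{lem:prof}. By that lemma, $\Om(t,\cdot)$ has exactly one positive critical point $r_1(t)$, and it is nondegenerate. Thus (D) holds with $n=1$. We set
\[
\Gamma=\int_0^T\lambda\,dt=\frac12\int_0^T|\Om''(t,r_1(t))|^{1/2}dt>0 .
\]

Perturbations are measured in the Gaussian norms
\[
\|w\|_{X_t}^2=\int_{\R^2}|w|^2\varrho\,dx,\qquad \varrho(t,x)=e^{|x|^2/4(1+t)} .
\]
For each real $w_0\in X_0$, equation \eqref{NS} has a unique global solution $\omega=W+w$ with $w(0)=w_0$ that is continuous in these norms \cite[Proposition 1.1]{Ga}. We write $v=\nabla^\perp\Delta^{-1}w$ for the velocity perturbation.

\begin{theorem}\label{thm:ex}
The vortex \eqref{W} has the following properties.
\begin{itemize}
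\item[1.] For each $t_0\in[0,T]$, every solution of the linearized Euler equation \eqref{LE} about $W(t_0)$ satisfies
\[
\|w(\tau)\|_{X_{t_0}}\le C(1+|\tau|)^2\|w(0)\|_{X_{t_0}} .
\]
In particular, \eqref{LE} has no exponentially growing mode of finite energy. The viscous operator $\mathcal L_\al$ for the same profile has an unstable eigenvalue for every large $\al$.

\item[2.] Let $\e>0$ and let $\al$ be large. If $\|w_0\|_{X_0}\le e^{-(\Gamma+\e)\sqrt\al}$, then the solution of \eqref{NS} satisfies
\[
\sup_{0\le t\le T}\|w(t)\|_{X_t}\le e^{-\e\sqrt\al/2}.
\]

\item[3.] Let $\e>0$ and let $\al$ be large. There is a real $w_0\in C_c^\infty(\R^2)$, supported in a fixed annulus, such that
\[
\|w_0\|_{H^k}\le C_{k,\e}\,e^{-(\Gamma-\e)\sqrt\al}\qquad\text{for all } k\ge0,
\]
and such that the solution of \eqref{NS} satisfies
\[
\sup_{0\le t\le T}\|v(t)\|_{L^2}\ge\al^{-4}.
\]
\end{itemize}
\end{theorem}

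The third statement excludes every stability estimate of the form $\|v(t)\|_{L^2}\le\al^{N}\|w_0\|_{H^k}$ for data of size $\al^{-N'}$, whatever $N$, $N'$ and $k$ are.

\subsection{Coercive estimates}

Let $\psi_{\ne}$ denote the non-radial part of $\psi$. Since
\[
\|\psi_\ne/r\|_{L^2}\le\|\pa_\theta\psi/r\|_{L^2}\le\|\nabla\psi_\ne\|_{L^2},
\]
testing $\Delta\psi=w$ with $\psi_\ne$ gives
\begin{equation}\label{BS}
\|\nabla\psi_\ne\|_{L^2}\le\|rw\|_{L^2}\le C\|w\|_{X_t}.
\end{equation}
The function $W'\varrho^{1/2}$ is bounded, and $(\pa_t+\Delta)\varrho=\varrho/(1+t)$. So every solution of \eqref{LNS} satisfies
\begin{equation}\label{Xen}
\frac12\frac d{dt}\|w\|_{X_t}^2+\|\nabla w\|_{X_t}^2\le\frac12\|w\|_{X_t}^2+C\al\|\nabla\psi_\ne\|_{L^2}\|w\|_{X_t}.
\end{equation}
In particular,
\begin{equation}\label{Xint}
\|w(t)\|_{X_t}\le C\|w(s)\|_{X_s}+C\al\int_s^t\|\nabla\psi_\ne\|_{L^2}\,dt' .
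\end{equation}

\begin{lemma}\label{lem:high}
If $w$ contains no modes $k=\pm1$, then
\begin{itemize}
\item $\|w(t)\|_{X_t}\le C\|w(s)\|_{X_s}$ for the solutions of \eqref{LNS};
\item $\|w(\tau)\|_{X_{t_0}}\le C\|w(0)\|_{X_{t_0}}$ for the solutions of \eqref{LE} about $W(t_0)$.
\end{itemize}
\end{lemma}

\begin{proof}
The radial mode solves the heat equation in the first case and is constant in the second. So let $w$ be real and contain only modes $|k|\ge2$.

Lemma \ref{lem:prof} provides $\Om_*(t)$ and $K$ with $W'/r=-K(\Om-\Om_*)$ and $0<K\le16/(5r^2)$. Define
\[
\mathcal E=\int_{\R^2}K^{-1}w^2dx-\int_{\R^2}|\nabla\psi|^2dx .
\]
Since $|k|\ge2$, we have $\int K\psi^2\le\frac45\int|\nabla\psi|^2$. From $\int|\nabla\psi|^2=-\int w\psi$ and the Cauchy--Schwarz inequality, we infer that $\int|\nabla\psi|^2\le\frac45\int K^{-1}w^2$. As $K^{-1}$ is comparable to $\varrho$, the form $\mathcal E$ is comparable to $\|w\|_{X_t}^2$.

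The transport term can be written as
\[
\pa_\theta\Big(\Om w-\frac{W'}r\psi\Big)=(\Om-\Om_*)\,\pa_\theta(w+K\psi)+\Om_*\pa_\theta w .
\]
Both terms on the right are orthogonal to $K^{-1}w+\psi$. Thus \eqref{LE} conserves $\mathcal E$. For \eqref{LNS} we find
\[
\frac{d\mathcal E}{dt}=\int w^2\,(\pa_t+\Delta)K^{-1}-2\int K^{-1}|\nabla w|^2+2\int w^2\le C\mathcal E,
\]
because $|(\pa_t+\Delta)K^{-1}|\le C\varrho$ by Lemma \ref{lem:prof}. Gronwall's inequality completes the proof.
\end{proof}

Let $\mathcal S(t,s):X_s\to X_t$ be the propagator of \eqref{LNS}. For the modes $k=\pm1$ we insert \eqref{up} and \eqref{BS} into \eqref{Xint}, and use $\min\lambda>0$. For the other modes we use Lemma \ref{lem:high}. This gives, for each $\eta>0$ and large $\al$,
\begin{equation}\label{full}
\|\mathcal S(t,s)\|\le C_\eta\,\al\exp\Big(\sqrt\al\int_s^t(\lambda+\eta)\Big).
\end{equation}

\subsection{Nonlinear estimate}

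Put $\eta_0=\frac14\min\lambda$ and $w_L(t)=\mathcal S(t,0)w_0$.

\begin{lemma}\label{lem:nl}
Let $|\eta|\le\eta_0$ and $m(t)=m_0\exp\big(\sqrt\al\int_0^t(\lambda+\eta)\big)$ with $m_0>0$. Suppose that $\|w_L(t)\|_{X_t}\le m(t)\le\al^{-3}$ on $[0,t_1]$. If $\al$ is large, then
\[
\|w(t)-w_L(t)\|_{X_t}\le C\al^{5/2}m(t)^2\qquad\text{on } [0,t_1].
\]
\end{lemma}

\begin{proof}
The perturbation $w$ solves \eqref{LNS} with the source $-\al\,v\cdot\nabla w$. Let $\mathcal D=\|w\|_{X_t}^2+\|\nabla w\|_{X_t}^2$. We have
\[
\|v\|_{L^\infty}\le C\big(\|w\|_{L^{4/3}}+\|w\|_{L^4}\big)\le C\mathcal D^{1/2},
\]
and hence $\|v\cdot\nabla w\|_{X_t}\le C\mathcal D$.

Assume that $\|w(s)\|_{X_s}\le2m(s)$ on $[0,t]$. The source adds $C\al\|w\|_{X_s}\mathcal D\le C\al^{-2}\mathcal D$ to the right side of \eqref{Xen}. With \eqref{BS}, we get
\[
\frac d{ds}\|w\|_{X_s}^2+\mathcal D\le C\al\,m(s)^2 .
\]
Multiply this by the decreasing function $p(s)=\exp\big(\sqrt\al\int_s^t(\lambda+\eta_0)\big)$ and integrate. Since $p(s)m(s)^2\le m(t)^2e^{-\eta_0\sqrt\al(t-s)}$, we obtain
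\[
\int_0^tp\,\mathcal D\,ds\le p(0)m(0)^2+C\al\int_0^tp\,m^2ds\le C\sqrt\al\,m(t)^2 .
\]
Duhamel's formula and \eqref{full} then yield
\[
\|w(t)-w_L(t)\|_{X_t}\le C\al^2\int_0^tp\,\mathcal D\,ds\le C\al^{5/2}m(t)^2 .
\]
For large $\al$ the right side is at most $m(t)/2$. By continuity, the assumption persists on $[0,t_1]$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ex}}

We begin with the first statement. For $k=\pm1$, formula \eqref{euler} shows that $\|\nabla\psi\|_{L^2}$ grows at most linearly under \eqref{LE}. Moreover $\big|\frac d{d\tau}\|w\|_{X_{t_0}}\big|\le C\|\nabla\psi\|_{L^2}$. Together with \eqref{BS} and Lemma \ref{lem:high}, this gives the quadratic bound.

A growing mode of finite energy has the form $w_k=W'\psi_k/(r(\Om-c))$ with $c\notin\R$. It therefore belongs to $X_{t_0}$, which the bound forbids. The unstable eigenvalue of $\mathcal L_\al$ is given by Theorem \ref{thm:spec}.

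For the second statement, take $\eta=\min(\eta_0,\e/4T)$ and $m_0=C_\eta\al\,e^{-(\Gamma+\e)\sqrt\al}$. By \eqref{full},
\[
\|w_L(t)\|_{X_t}\le m(t)\le C_\eta\al\,e^{-3\e\sqrt\al/4}.
\]
Lemma \ref{lem:nl} gives $\|w(t)\|_{X_t}\le2m(t)$, which is the claim.

For the third statement, let $\tilde w$ solve \eqref{LNS} with
\[
\tilde w(0)=\re\big(-r^{-2}(r^4\overline{g_{0,1}})'\,e^{i\theta}\big),
\]
and let $\tilde v$ be its velocity. The datum is smooth and supported in a fixed annulus, and $\|\tilde w(0)\|_{H^k}\le C_k\al^{(k+1)/4}$. Let $t_*$ maximize
\[
Q(t)=\|\tilde v(t)\|_{L^2}\exp\Big(-\sqrt\al\int_0^t(\lambda-\eta_0)\Big)
\]
over $[0,T]$. Theorem \ref{thm:growth} gives $Q(t)\le e^{\sqrt\al(\eta_0t+o(1))}$ uniformly in $t$, and $Q(T)\ge e^{\sqrt\al(\eta_0T-o(1))}$. It follows that $t_*\to T$ and
\begin{equation}\label{tstar}
\|\tilde v(t_*)\|_{L^2}\ge e^{\sqrt\al(\Gamma-o(1))}.
\end{equation}
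Since $Q(t_*)$ is exponentially large, \eqref{Xint} gives
\[
\|\tilde w(t)\|_{X_t}\le C\sqrt\al\,Q(t_*)\exp\Big(\sqrt\al\int_0^t(\lambda-\eta_0)\Big).
\]

Now set $w_0=2\al^{-4}\,\tilde w(0)/\|\tilde v(t_*)\|_{L^2}$. By \eqref{tstar}, it satisfies the stated Sobolev bounds. Lemma \ref{lem:nl} applies on $[0,t_*]$, with $\eta=-\eta_0$ and $m(t_*)=C\al^{-7/2}$. Hence
\[
\|w(t_*)-w_L(t_*)\|_{X_{t_*}}\le C\al^{-9/2}.
\]
Using \eqref{BS} for the non-radial part of $w-w_L$, we conclude that
\[
\|v(t_*)\|_{L^2}\ge2\al^{-4}-C\al^{-9/2}\ge\al^{-4}. \tag*{\qed}
\]

\section{Appendix}

We establish here the properties of the profile \eqref{W} used in Section 5.

\begin{lemma}\label{lem:prof}
There is $\mu_0>0$ such that the following holds on $[0,T]$ whenever $s_0+T\le\mu_0$.
\begin{itemize}
\item[1.] $\Om(t,\cdot)$ has exactly one positive critical point, and it is nondegenerate.
\item[2.] There are a smooth function $\Om_*(t)$ and a smooth radial function $K(t,x)$ such that
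\[
W'=-rK(\Om-\Om_*),\qquad 0<K\le\frac{16}{5r^2}.
\]
\item[3.] $K^{-1}=\Xi\varrho$, where $\Xi$, $1/\Xi$, $\pa_t\Xi$, $(1+r)\nabla\Xi$ and $\nabla^2\Xi$ are bounded.
\end{itemize}
\end{lemma}

\begin{proof}
Put $s_1=t+s_0$, $\mu=s_1/(t+1)\le\mu_0$ and $z=r^2/4s_1$. Then $2s_1\Om=f(z)$ and $-s_1\pa_zW=d(z)$, where
\[
f(z)=\frac{(1-e^{-z})-2(1-e^{-\mu z})}z,\qquad d(z)=e^{-z}-2\mu^2e^{-\mu z}.
\]
Moreover,
\[
-z^2f'(z)=M(z):=\int_0^zy\,d(y)\,dy .
\]
The function $d$ has a single zero, at $z_*=(1-\mu)^{-1}\log\frac1{2\mu^2}$. This zero is simple, and $d$ is positive before it and negative after it. Since $M(\infty)=-1$, the function $M$ has exactly one positive zero $z_1$. It is simple, and $z_1>z_*$. This proves the first property.

Thus $f$ decreases on $(0,z_1)$ and increases to $0$ on $(z_1,\infty)$. As $\mu\to0$, we have $z_*\to\infty$ and $\mu z_*^2\to0$. So for small $\mu$,
\begin{equation}\label{app}
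M(z)\ge1-(1+z)e^{-z}-\mu^2z^2\ge\tfrac12\quad\text{on } [10,z_*+1],\qquad f(z_*+1)>0 .
\end{equation}
In particular, $f-f(z_*)$ vanishes only at $z_*$. The zero is simple, and the function has the same sign as $d$. Set
\[
\Om_*=\frac{f(z_*)}{2s_1},\qquad K=\frac{d(z)}{s_1\,(f(z)-f(z_*))}.
\]
Then $K$ is smooth and positive, and $W'=-rK(\Om-\Om_*)$. It remains to show that
\[
\frac{r^2K}4=R(z):=\frac{z\,d(z)}{f(z)-f(z_*)}\le\frac45 .
\]

{\bf Case 1.} $0\le z\le10$. As $\mu\to0$, $R$ converges uniformly to $z^2/(e^z-1)$, and
\[
\frac{z^2}{e^z-1}\le\frac z{1+z/2+z^2/6}\le\Big(\frac12+\frac2{\sqrt6}\Big)^{-1}<\frac45 .
\]

{\bf Case 2.} $10\le z<z_*$. Here
\[
d(z)=e^{-z}\big(1-e^{-(1-\mu)(z_*-z)}\big)\le e^{-z}\min(1,z_*-z).
\]
By \eqref{app}, $f(z)-f(z_*)\ge(z_*-z)/(2zz_*)$. Hence $R\le2z^2(z+1)e^{-z}\le\frac12$.
\smallskip

{\bf Case 3.} $z>z_*$. Here
\[
z|d(z)|=2\mu^2ze^{-\mu z}\big(1-e^{-(1-\mu)(z-z_*)}\big)\le2\mu\min(1,z-z_*).
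\]
By \eqref{app} and the shape of $f$, we have $f(z)\le f(z_*+1)$ for $z\ge z_*+1$. Therefore
\[
f(z_*)-f(z)\ge\frac{\min(1,z-z_*)}{2(z_*+1)^2}.
\]
Hence $R\le4\mu(z_*+1)^2$, which is less than $\frac45$ for small $\mu$. This proves the second property.
\smallskip

Finally, $\varrho=e^{\mu z}$, so that
\[
\Xi=\frac{s_1\,(f(z_*)-f(z))}{2\mu^2\big(1-e^{-(1-\mu)(z-z_*)}\big)}.
\]
We have $f(z_*)>0$, and $f(z)=-1/z$ up to exponentially small terms as $z\to\infty$. The third property follows.
\end{proof}

\end{document}
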